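\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\rdim}{\mathrm{rdim}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Mean dimension of semi-algebraic systems]{A variational principle for the mean dimension of semi-algebraic systems}
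\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that mean dimension equals the metric mean dimension of the natural metric, and equals the supremum of the rate distortion dimensions of invariant measures, for subshifts defined by polynomial equations and inequalities over any countably infinite amenable group, and for Brody curves in any projective variety. No marker property is assumed. These systems have zero mean dimension exactly when they have finite entropy. We also prove variational principles for sofic metric mean dimension. The main tool is a bound for the covering numbers of a real algebraic set by its width, with constants that are only exponential in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The variational principle for entropy expresses a topological invariant as the supremum of a quantity attached to invariant measures. When the entropy is infinite, the basic topological invariant is Gromov's mean dimension \cite{Gr}, and one would like a principle of the same form for it.

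Lindenstrauss and Weiss \cite{LW} introduced metric mean dimension, the growth rate against $|\log\e|$ of the entropy $S(\X,d,\e)$ at scale $\e$. For a countably infinite amenable group $G$ acting on a compact metric space $(\X,d)$, one has
\begin{equation}\label{LW}
\mdim(\X)\le\underline{\mdim}_{\rm M}(\X,d)\le\overline{\mdim}_{\rm M}(\X,d).
\end{equation}
On the measure-theoretic side, each $\mu$ in the set $M(\X,G)$ of invariant probability measures has a rate distortion function $R_\mu(\e)$. Its growth rate against $|\log\e|$ is the rate distortion dimension. We recall the two main results that join these sides; the definitions are in Section 2.

\begin{theorem}[Lindenstrauss--Tsukamoto \cite{LT1} for $\Z$, Chen--Dou--Zheng \cite{CDZ} for amenable groups]\label{th-old1}
If $(\X,d)$ has tame growth of covering numbers, then
$$\overline{\mdim}_{\rm M}(\X,d)=\limsup_{\e\to0}\frac{\sup_{\mu\in M(\X,G)}R_\mu(\e)}{|\log\e|},$$
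and the same holds for $\underline{\mdim}_{\rm M}$ with $\liminf$.
\end{theorem}

\begin{theorem}[Lindenstrauss--Tsukamoto \cite{LT2}]\label{th-old2}
If a $\Z$-system has the marker property, then
$$\mdim(\X)=\min_d\sup_{\mu\in M(\X,\Z)}\overline{\rdim}(\mu,d),$$
where $d$ runs over the compatible metrics.
\end{theorem}

Theorem \ref{th-old1} does not reach the topological invariant, and in general its supremum cannot be moved outside the limit; see \cite{LT1,CP}. Theorem \ref{th-old2} has neither defect, but the marker property excludes periodic points, and the minimizing metric has to be specially constructed. Gutman, Pessil and Wang \cite{GPW} recently extended Theorem \ref{th-old2} to systems whose mean dimension equals Meyerovitch's dynamical dimension \cite{Me}. This condition fails already for the identity map of an interval, and the metric is again part of the conclusion.

The systems that motivated Gromov are spaces of solutions of equations. They typically have periodic points, and they come with a metric. Is the mean dimension of such a system the supremum of the rate distortion dimensions for its own metric? Equality in \eqref{LW} for a natural metric has been known in cases where both sides can be computed, notably for algebraic actions (Li--Liang \cite{LL}) and for Brody curves in $\C P^N$ (Tsukamoto \cite{T2}; see \cite{T3} for the rate distortion theory). We answer the question for all systems defined by local polynomial conditions, without computing either side.

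Let $K=[-1,1]^a$, and let $G$ act on $K^G$ by $(gx)_h=x_{hg}$. A {\it semi-algebraic subshift of finite type} is a nonempty set
\begin{equation}\label{sft}
\X=\{x\in K^G:(gx)|_W\in\mathcal L\text{ for all }g\in G\},
\end{equation}
where $W\subset G$ is finite and $\mathcal L\subset K^W$ is compact and semi-algebraic. A {\it semi-algebraic subshift} is the image of such a system under a coordinate projection of the alphabet. This class includes the finitely presented algebraic actions and the bounded solution sets of polynomial lattice equations, and it is closed under continuous semi-algebraic block maps. A compatible metric $d$ on a subshift is {\it standard} if
\begin{equation}\label{standard}
c\,|x_e-y_e|_\infty\le d(x,y)\le\sum_{g\in G}\alpha_g|x_g-y_g|_\infty
\end{equation}
for some $c>0$ and some summable positive weights $\alpha_g$.

\begin{theorem}\label{th-main}
Let $\X$ be a semi-algebraic subshift over a countably infinite amenable group $G$, with a standard metric $d$. Then
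\begin{equation}\label{vp}
\begin{split}
\mdim(\X)&=\underline{\mdim}_{\rm M}(\X,d)=\overline{\mdim}_{\rm M}(\X,d)\\
&=\sup_{\mu\in M(\X,G)}\underline{\rdim}(\mu,d)=\sup_{\mu\in M(\X,G)}\overline{\rdim}(\mu,d).
\end{split}
\end{equation}
Moreover, there is a constant $C$ such that
\begin{equation}\label{sharp}
S(\X,d,\e)\le\mdim(\X)\,|\log\e|+C\qquad(0<\e\le1).
\end{equation}
In particular, $\mdim(\X)=0$ if and only if $\X$ has finite topological entropy.
\end{theorem}

The method is not confined to conditions of finite range. Let $M\subset\C P^N$ be a projective variety, possibly singular. Let $\B(M)$ be the space of Brody curves in $M$, that is, of holomorphic maps $f:\C\to M$ with $|df|\le1$. Give it the metric $d(f,g)=\max_{|z|\le1}\dist(f(z),g(z))$.

\begin{theorem}\label{th-brody}
Let a sufficiently fine square lattice $\Gamma\subset\C$ act on $\B(M)$ by translations. Then \eqref{vp} holds for $(\B(M),d)$. Moreover, $\mdim(\B(M))=0$ if and only if $\B(M)$ has finite topological entropy.
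\end{theorem}

Chen, Dou and Zheng \cite{CDZ} raised the question of variational principles for sofic mean dimensions. In Section 6 we define a sofic rate distortion function $R_{\Sigma,\mu}$ and compare it with Li's sofic metric mean dimension \cite{Li}.

\begin{theorem}\label{th-sofic}
Let $G$ be a countably infinite group with a sofic approximation $\Sigma$, and let $(\X,d)$ be a $G$-system whose sofic entropy is not $-\infty$.
\begin{enumerate}
\item If $(\X,d)$ has tame growth of covering numbers, then both formulas of Theorem \ref{th-old1} hold for the sofic metric mean dimensions and $R_{\Sigma,\mu}$.
\item If $\X$ is a semi-algebraic subshift of finite type and $d$ is standard, then the upper and lower sofic metric mean dimensions have a common value $b$, and
$$b=\sup_{\mu\in M(\X,G)}\underline{\rdim}_\Sigma(\mu,d)=\sup_{\mu\in M(\X,G)}\overline{\rdim}_\Sigma(\mu,d).$$
Moreover $S_\Sigma(\X,d,\e)\le b|\log\e|+C$ for $0<\e\le1$, so $b=0$ if and only if the sofic entropy is finite.
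\end{enumerate}
\end{theorem}

For non-amenable groups we do not know whether $b$ always equals Li's topological sofic mean dimension; see Remark \ref{rem-sofic}. For finitely presented algebraic actions, the relations between these dimensions were already studied by linear methods \cite{LL,Ha}.

The main step is a converse to \eqref{LW} in finite dimensions (Theorem \ref{th-ball}). If a real algebraic set of bounded degree has more than $C^n\e^{-k}$ distinguishable points at scale $\e$, then each of its neighborhoods contains a $k$-dimensional ball of radius $\e^2/2$. The radius does not depend on the ambient dimension $n$, and the loss $C^n$ becomes a constant after we take logarithms and divide by the volume. The ball gives both a lower bound for mean dimension and an invariant measure.

This use of semi-algebraic geometry is in the spirit of Yomdin's work on entropy \cite{Y}. The counting in Claim \ref{claim-cubes} is Vitushkin's argument (see \cite{YC}), and the use of a random subspace goes back to Kashin \cite{Ka}. The construction of invariant measures follows Misiurewicz \cite{Mis} and Kerr--Li \cite{KL}.

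Section 2 contains the definitions and introduces polynomial models. Section 3 proves the finite-dimensional theorem. Theorems \ref{th-main}, \ref{th-brody} and \ref{th-sofic} are proved in Sections 4, 5 and 6 respectively.

\section{Mean dimension, rate distortion function and polynomial models}

Until Section 6, $G$ is a countably infinite amenable group.

\subsection{Mean dimension and rate distortion function}
For a compact metric space $(\X,d)$, let $\#(\X,d,\e)$ be the least number of open sets of diameter less than $\e$ that cover $\X$. The space has {\it tame growth of covering numbers} if $\e^\kappa\log\#(\X,d,\e)\to0$ as $\e\to0$ for every $\kappa>0$. The {\it width} ${\rm Widim}_\e(\X,d)$ is the least dimension of a polyhedron that receives a continuous map from $\X$ whose fibers have diameter less than $\e$.

If $G$ acts on $\X$ and $F\subset G$ is finite, put $d_F(x,y)=\max_{g\in F}d(gx,gy)$ and
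$$S(\X,d,\e)=\lim_F\frac{\log\#(\X,d_F,\e)}{|F|},\qquad
\mdim(\X)=\sup_{\e>0}\lim_F\frac{{\rm Widim}_\e(\X,d_F)}{|F|}.$$
The limits are taken as $F$ becomes more and more left invariant. The topological entropy is $\sup_\e S(\X,d,\e)$. The upper and lower metric mean dimensions are the upper and lower limits of $S(\X,d,\e)/|\log\e|$ as $\e\to0$.

For $\mu\in M(\X,G)$, let $R_\mu(\e,F)$ be the infimum of the mutual information $I(\xi;\eta)$ over random variables $\xi\in\X$ of law $\mu$ and $\eta\in\X^F$ with
\begin{equation}\label{distortion}
\E\frac1{|F|}\sum_{g\in F}d(g\xi,\eta_g)<\e.
\end{equation}
Fix a F{\o}lner sequence. Let $\overline R_\mu(\e)$ and $\underline R_\mu(\e)$ be the upper and lower limits of $R_\mu(\e,F)/|F|$ along it; either may serve as $R_\mu$ in Theorem \ref{th-old1}. Set
$$\overline{\rdim}(\mu,d)=\limsup_{\e\to0}\frac{\overline R_\mu(\e)}{|\log\e|},\qquad
\underline{\rdim}(\mu,d)=\liminf_{\e\to0}\frac{\underline R_\mu(\e)}{|\log\e|}.$$
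Replacing $\xi$ by a representative of a member of a cover that contains it gives
\begin{equation}\label{easy}
\overline R_\mu(\e)\le S(\X,d,\e).
\end{equation}

\subsection{Polynomial models}
A set $A\subset\R^n$ has {\it complexity $(m,D)$}, where $D\ge2$, if it is a coordinate projection of a compact subset of $\R^m$ defined by polynomial equations of degree at most $D$. There is no restriction on the number of equations or on their coefficients.

An inequality $P\ge0$ can be replaced by the equation $P=y^2$ at the cost of one variable. A compact semi-algebraic set is a finite union of sets defined by non-strict inequalities \cite[Theorem 2.7.2]{BCR}, and a finite union of algebraic sets is algebraic. Hence every compact semi-algebraic set has some complexity.

We extend patterns $u\in(\R^a)^F$ by zero and regard them as points of $(\R^a)^G$.

\begin{definition}
A pair of nonempty subshifts $\X\subset\Y\subset K^G$ has {\it polynomial models} if there are a F{\o}lner sequence $\{F_n\}$, a constant $C$ and sets $A_n\subset K^{F_n}$ with the following properties for all large $n$.
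\begin{enumerate}
\item[(M1)] $A_n$ has complexity $(C|F_n|,C)$.
\item[(M2)] $\X|_{F_n}\subset A_n$.
\item[(M3)] For every finite $F\subset G$ and $\theta>0$ there is a finite $L\subset G$ such that, for all large $n$, the pattern $(gu)|_F$ is within $\theta$ of $\Y|_F$ whenever $u\in A_n$ and $Lg\subset F_n$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-models}
If $\X$ is a semi-algebraic subshift, then $(\X,\X)$ has polynomial models.
\end{lemma}
\begin{proof}
For the system \eqref{sft}, let $A_n$ consist of the $u\in K^{F_n}$ with $(gu)|_W\in\mathcal L$ whenever $Wg\subset F_n$. Each of these conditions uses its own copy of the auxiliary variables of $\mathcal L$, so (M1) holds. Property (M2) is clear. A limit of patterns that satisfy the conditions on larger and larger windows lies in $\X$, which gives (M3). All three properties survive a coordinate projection of the alphabet.
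\end{proof}

\subsection{Grids and balls}
On $\R^n$ let $|\cdot|$ be the Euclidean norm, and put $\|x\|=|x|/\sqrt n\le|x|_\infty$. A {\it $\delta$-grid} is a translate of the partition of $\R^n$ into half-open coordinate cubes of side $\delta$. We write $[x]$ for the cell containing $x$.

\begin{lemma}\label{lem-grid}
Fix a $\delta$-grid in $\R^n$.
\begin{enumerate}
\item A $\|\cdot\|$-ball of radius $2\delta$ meets at most $e^{4n}$ cells.
\item Let $\xi\in\R^n$ be a bounded random vector, and let $\zeta\in\R^n$ be a function of a random variable $\eta$. If $\E|\xi-\zeta|_1\le B\delta n$, then
$$I(\xi;\eta)\ge H([\xi])-(B+2)n.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Index the cells by $\Z^n$, and note that $\sum_{j\in\Z^n}e^{-|j|_1}\le e^n$. In (1), the indices differ from that of the center by vectors $j$ with $|j|_1\le3n$, and there are at most $e^{3n}e^n$ of these. In (2), the difference $J$ of the indices of $\xi$ and $\zeta$ satisfies $\E|J|_1\le(B+1)n$. Gibbs' inequality gives $H([\xi]\mid\eta)\le H(J)\le\E|J|_1+n$.
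\end{proof}

A {\it $(k,\theta)$-ball} in $U\subset\R^n$ is a continuous map
$$\beta:\{v\in E:\|v\|\le\theta\}\to U\quad\text{with}\quad\|\beta(v)-\beta(v')\|\ge\|v-v'\|,$$
where $E\subset\R^n$ is a linear subspace of dimension $k$. We say that $A$ {\it has $(k,\theta)$-balls} if every neighborhood of $A$ contains one.

\begin{lemma}\label{lem-ball}
Let $\beta$ be a $(k,\theta)$-ball in $U$.
\begin{enumerate}
\item If a continuous map from $U$ to a polyhedron $P$ has fibers of $|\cdot|_\infty$-diameter less than $\theta$, then $\dim P\ge k$.
\item The image under $\beta$ of normalized Lebesgue measure gives mass at most $(\delta/\theta)^k$ to each cell of a $\delta$-grid.
\end{enumerate}
\end{lemma}
\begin{proof}
A closed ball of radius $\theta$ in a $k$-dimensional normed space has ${\rm Widim}_\theta=k$; see \cite[p.~333]{Gr} or \cite[Proposition 2.1]{T1}. This gives (1). For (2), the preimage of a cell has diameter at most $\delta$, so it lies in a ball of radius $\delta$.
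\end{proof}

\section{Covering numbers and balls in real algebraic sets}

\begin{theorem}\label{th-ball}
There is an absolute constant $C_0$ with the following property. Let $A\subset[-1,1]^n$ have complexity $(m,D)$, let $0<\e\le1$, and let $k\ge1$ be an integer. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $A$ meets at most $(C_0D)^{4m}\e^{-k}$ cells of any $\e$-grid;
\item[(b)] $A$ has $(k,\e^2/2)$-balls.
\end{enumerate}
\end{theorem}

The idea is to thicken $A$ to a smooth domain and to move inside it in the directions of a subspace $E$. Motion is obstructed only at boundary points whose normal vector nearly lies in $E$. Since the set of pairs (point, normal) has dimension at most $n$, a random $k$-dimensional $E$ is obstructed in only about $\e^{-k}$ places.

\begin{proof}
If $k>n$, then (a) is trivial. So assume $k\le n$, and fix an open neighborhood $U\subset(-2,2)^n$ of $A$. We show that either (a) holds or $U$ contains a $(k,\e^2/2)$-ball.

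Let $A$ be the projection of the compact set $\{P_1=\dots=P_r=0\}\subset\R^m$. Adjoin one more variable, and write points of $\R^{m+1}$ as $(x,y)$ with $x\in\R^n$. For large $\rho$, the polynomial
$$h=\sum_jP_j^2+(|x|^2+|y|^2-\rho^2)^2$$
is nonnegative and proper, has degree at most $2D$, and its zero set projects onto $A$. Choose a regular value $t>0$ of $h$ so small that $\{h\le t\}$ projects into $U$.

Consider the algebraic set
$$\widetilde N=\{(x,y,\nu,\lambda):h=t,\ \nabla_yh=0,\ \nu=\lambda\nabla_xh,\ |\nu|^2=n\}\subset\R^{m+n+2}.$$
Let $N\subset\R^{2n}$ be its image under the map $(x,y,\nu,\lambda)\mapsto(x,\nu)$.

\begin{claim}\label{claim-cubes}
There is an $\e$-grid in $\R^{2n}$ such that $N$ meets at most $(C_1D)^{4m}\e^{-n}$ of its closed cubes, where $C_1$ is absolute.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim-cubes}]
The semi-algebraic set $N$ contains a smooth submanifold of dimension $\dim N$ that lifts smoothly to $\widetilde N$. On the lift we have $\nu\cdot dx=\lambda\,dh=0$. So the submanifold is isotropic for the symplectic form $\sum d\nu_j\wedge dx_j$, and $\dim N\le n$.

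A {\it flat} of a grid is an affine subspace spanned by a face of one of its cubes. For a generic translate of the grid, $N$ misses every flat of codimension greater than $n$. We count the other flats that meet $N$. Such a flat is given by a set of $j\le n$ coordinates and by their values. The vector of values has squared length at most $5n$, because $|x|^2+|\nu|^2\le5n$ on $N$. A sum of $e^{-s^2}$ over a translate of $\e\Z$ is at most $1+\sqrt\pi/\e\le3/\e$. Hence at most $2^{2n}e^{5n}(3/\e)^n$ flats meet $N$.

The preimage of a flat in $\widetilde N$ is defined by equations of degree at most $2D$. By Milnor's bound \cite{Mil}, it has at most $(4D)^{m+n+2}$ connected components. The same bound then holds for the intersection of the flat with $N$.

Given a closed cube that meets $N$, choose a face of least dimension that meets $N$. Then $N$ misses the relative boundary of this face. So the relative interior of the face contains a whole component of the intersection of $N$ with the corresponding flat. Different faces spanning the same flat give different components, and each face belongs to at most $2^{2n}$ cubes. Since $n\le m$, the claim follows.
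\end{proof}

Given a $k$-dimensional subspace $E\subset\R^n$, call a cube of this grid {\it bad} if it contains a point $(x,\nu)\in N$ with $\dist(\nu,E)\le\e|\nu|$.

\begin{claim}\label{claim-bad}
For some $E$ there are at most $(C_2D)^{4m}\e^{-k}$ bad cubes, where $C_2$ is absolute.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim-bad}]
Choose $E$ uniformly at random. Let $g=(g',g'')$ be a standard Gaussian vector in $\R^k\times\R^{n-k}$. For fixed $\nu\ne0$ and $s>0$, rotation invariance gives
\begin{align*}
\p\big(\dist(\nu,E)\le s|\nu|\big)&=\p(|g''|\le s|g|)\le\E\exp\Big(\frac{|g|^2}4-\frac{|g''|^2}{4s^2}\Big)\\
&=2^{k/2}\Big(\frac12+\frac1{2s^2}\Big)^{-(n-k)/2}\le2^{n/2}s^{n-k}.
\end{align*}
In each cube that meets $N$, fix a point $(x,\nu)\in N$. Within the cube the second coordinate varies by at most $\e\sqrt n=\e|\nu|$. So if the cube is bad, then $\dist(\nu,E)\le2\e|\nu|$. This has probability at most $2^{n/2}(2\e)^{n-k}$, and we sum over the cubes in Claim \ref{claim-cubes}.
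\end{proof}

Fix such an $E$. The $x$-projection of a cube has $\|\cdot\|$-diameter $\e$. If every point of $A$ is within $\|\cdot\|$-distance $\e$ of the projection of a bad cube, then (a) follows from Lemma \ref{lem-grid}(1). Otherwise there is a zero $(x_0,y_0)$ of $h$ such that $x_0$ is at distance more than $\e$ from all these projections.

Let $Q=\{h=t,\ \|x-x_0\|\le\e\}$, and let $\pi$ be the orthogonal projection of $\R^n$ onto $E^\perp$. Since $t$ is a regular value, at each point of $Q$ we have
\begin{equation}\label{transverse}
\nabla_yh\ne0\qquad\text{or}\qquad|\pi\nabla_xh|>\e|\nabla_xh|.
\end{equation}

\begin{claim}\label{claim-field}
There is a smooth compactly supported vector field $Z=(Z_x,Z_y)$ on $\R^{m+1}$ such that $dh(Z)=1$ near $Q$, and such that everywhere
$$Z_x\in E^\perp,\qquad|Z_x|\,|\nabla_xh|\le1/\e.$$
\end{claim}
\begin{proof}[Proof of Claim \ref{claim-field}]
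Near a point of $Q$, use one of the fields
$$\Big(0,\frac{\nabla_yh}{|\nabla_yh|^2}\Big)\qquad\text{or}\qquad\Big(\frac{\pi\nabla_xh}{|\pi\nabla_xh|^2},0\Big),$$
according to the two cases of \eqref{transverse}. Away from $Q$ use the zero field. The requirements are convex, so a partition of unity patches these fields together.
\end{proof}

For $v\in E$ with $\|v\|\le\e^2/2$, consider the bounded smooth vector field
$$Z^v=(v,0)-\langle\nabla_xh,v\rangle Z.$$
Its $x$-component satisfies $\|Z^v_x\|\le(1+1/\e)\|v\|\le\e$. So its trajectory from $(x_0,y_0)$ stays in $\{\|x-x_0\|\le\e\}$ during the time interval $[0,1]$. If this trajectory reached $\{h=t\}$, it would first do so at a point of $Q$. That is impossible, since $dh(Z^v)=0$ near $Q$. Hence the trajectory stays in $\{h<t\}$.

Let $\beta(v)\in U$ be its $x$-coordinate at time $1$. Then $\beta$ is continuous. Since $Z_x\in E^\perp$, the orthogonal projection of $\beta(v)-x_0$ to $E$ is $v$. Therefore $\|\beta(v)-\beta(v')\|\ge\|v-v'\|$, and $\beta$ is a $(k,\e^2/2)$-ball in $U$.
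\end{proof}

\section{Amenable variational principle}

In this section $(\X,\Y)$ is a pair with polynomial models $A_n\subset\R^{a|F_n|}$, and $d$ is a standard metric on $\Y$. Call $s>0$ {\it admissible} if, for some $\theta>0$, the set $A_n$ has $(\lceil s|F_n|\rceil,\theta)$-balls for infinitely many $n$. Let $b\in[0,a]$ be the supremum of the admissible numbers, with $b=0$ if there are none.

\subsection{The upper bound}

\begin{proposition}\label{prop-upper}
There is a constant $C$ such that $S(\X,d,\e)\le b|\log\e|+C$ for $0<\e\le1$.
\end{proposition}
\begin{proof}
Fix $s>b$ and $0<\e\le1$. For all large $n$, alternative (b) of Theorem \ref{th-ball} fails for $A_n$ with $k=\lceil s|F_n|\rceil$. By (M1) and (M2), the set $\X|_{F_n}$ meets at most $e^{C'|F_n|}\e^{-k}$ cells of an $\e$-grid, where $C'$ is independent of $s$, $\e$ and $n$.

Choose a finite $L\subset G$ with $\sum_{g\notin L}\alpha_g<\e/2$. Suppose that $x|_{F_n}$ and $y|_{F_n}$ lie in the same cell. Then $d(gx,gy)\le(1+\sum\alpha_h)\e$ whenever $Lg\subset F_n$. The other $o(|F_n|)$ elements $g\in F_n$ are handled by translates of a fixed cover of $\X$ by sets of diameter less than $\e$. Hence
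$$S(\X,d,C''\e)\le s|\log\e|+C'$$
for a constant $C''\ge1$ that depends only on the weights. Let $s\downarrow b$ and rescale $\e$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop-lower}
Let $s$ be admissible. Then
\begin{enumerate}
\item $\mdim(\Y)\ge s$;
\item there are $\mu\in M(\Y,G)$ and $C$ such that $\underline R_\mu(\e)\ge s|\log\e|-C$ for all small $\e>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Pass to a subsequence along which the $1/n$-neighborhood $U_n$ of $A_n$, in the supremum norm, contains a $(k_n,\theta)$-ball with $k_n\ge s|F_n|$. We regard $U_n$ as a subset of the compact space $\widetilde K^G$, where $\widetilde K=[-2,2]^a$. By (M3), for each neighborhood $\mathcal N$ of $\Y$ in $\widetilde K^G$ there is a finite $L\subset G$ such that, for large $n$,
\begin{equation}\label{near}
gu\in\mathcal N\quad\text{whenever }u\in U_n\text{ and }Lg\subset F_n.
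\end{equation}

(1) Fix $\kappa>0$. By Downarowicz, Huczek and Zhang \cite{DHZ}, $G$ can be partitioned into right translates of finitely many finite shapes, all as left invariant as we wish. If they are sufficiently invariant, then for each shape $T$ there is a continuous map $\psi_T$ from $\Y$ to a polyhedron $P_T$ such that
$$\dim P_T\le(\mdim(\Y)+\kappa)|T|$$
and
\begin{equation}\label{fibers}
\psi_T(x)=\psi_T(y)\quad\Longrightarrow\quad\max_{g\in T}|x_g-y_g|_\infty<\theta.
\end{equation}
Here we used the first inequality in \eqref{standard}. Polyhedra are absolute neighborhood retracts, so the maps $\psi_T$ extend to a closed neighborhood $\mathcal N$ of $\Y$. By compactness, \eqref{fibers} still holds on $\mathcal N$ after we shrink it.

Take $L$ as in \eqref{near}. The tiles $Tg$ with $(T\cup L)g\subset F_n$ cover all but $o(|F_n|)$ elements of $F_n$. Send $u\in U_n$ to the points $\psi_T(gu)$, one for each such tile, together with the coordinates of $u$ outside these tiles. This is a continuous map with fibers of $|\cdot|_\infty$-diameter less than $\theta$. By Lemma \ref{lem-ball}(1),
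$$s|F_n|\le k_n\le(\mdim(\Y)+\kappa)|F_n|+o(|F_n|).$$
Since $\kappa$ is arbitrary, (1) follows.

(2) Let $\nu_n$ be the measure on $U_n$ given by Lemma \ref{lem-ball}(2), and put
$$\mu_n=\frac1{|F_n|}\sum_{g\in F_n}g_*\nu_n.$$
Along a subsequence, $\mu_n$ converges to an invariant measure $\mu$. It is supported on $\Y$ by \eqref{near}.

Fix $0<\e<\min\{\theta,1\}$. Choose an $\e$-grid in $\R^a$ whose cell boundaries are null for the law of the coordinate $x_e$ under $\mu$. Let $\mathcal P^F$ be the finite partition of $\widetilde K^G$ according to the cells containing $x_g$, $g\in F$. Lemma \ref{lem-ball}(2) gives
$$H_{\nu_n}(\mathcal P^{F_n})\ge s|F_n|\log(\theta/\e).$$
Fix a finite $F$. The sets $Fg$, $g\in F_n$, cover all but $o(|F_n|)$ elements of $F_n$ exactly $|F|$ times. By Shearer's inequality and concavity of entropy,
$$H_{\nu_n}(\mathcal P^{F_n})\le\frac1{|F|}\sum_{g\in F_n}H_{\nu_n}(\mathcal P^{Fg})+o(|F_n|)\le\frac{|F_n|}{|F|}H_{\mu_n}(\mathcal P^F)+o(|F_n|).$$
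Letting $n\to\infty$, we get $H_\mu(\mathcal P^F)\ge s|F|\log(\theta/\e)$.

Now let $\xi$ have law $\mu$, and let $\eta\in\Y^F$ satisfy \eqref{distortion}. By \eqref{standard}, Lemma \ref{lem-grid}(2) applies to $\xi|_F$ and $\zeta=((\eta_g)_e)_{g\in F}$, with $B=1/c$. Therefore
$$I(\xi;\eta)\ge s|F|\log(\theta/\e)-(2+1/c)a|F|.$$
This holds for every $F$ and every small $\e$, with the same measure $\mu$.
\end{proof}

Together, the two propositions show that for every pair with polynomial models,
\begin{equation}\label{pair}
\overline{\mdim}_{\rm M}(\X,d)\le b\le\min\Big\{\mdim(\Y),\ \sup_{\mu\in M(\Y,G)}\underline{\rdim}(\mu,d)\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th-main}]
By Lemma \ref{lem-models} we may take $\Y=\X$. Then \eqref{LW}, \eqref{easy} and \eqref{pair} show that all five quantities in \eqref{vp} equal $b$. Proposition \ref{prop-upper} gives \eqref{sharp}, so zero mean dimension implies finite entropy. The converse follows from \eqref{LW}.
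\end{proof}

\begin{remark}
Polynomial conditions cannot be replaced by smooth ones. Every closed set is the zero set of a smooth function, and the full shift over the middle-thirds Cantor set has mean dimension $0$ and metric mean dimension $\log2/\log3$.
\end{remark}

\section{Brody curves}

Embed $\C P^N$ in the space of Hermitian matrices by $[v]\mapsto vv^*/|v|^2$. This places it in a cube $K=[-1,1]^a$ and induces a multiple of the Fubini--Study metric. For a holomorphic curve $f$ we use the normalization $|df|=|\partial_xf|$, with the Hilbert--Schmidt norm, and we write
$$\B_\lambda=\{f:\C\to M\text{ holomorphic}:|df|\le\lambda\}.$$
Other normalizations differ by a rescaling of $\C$. Each $f\in\B_2$ has an entire lift $\hat f:\C\to\C^{N+1}\setminus\{0\}$, and $0\le\Delta\log|\hat f|\le C$ uniformly in $f$. We write $D(p,r)$ for the disc with center $p$ and radius $r$.

We repeatedly use the following local fact. Suppose that $\varphi$ is smooth and $|\Delta\varphi|\le C$. On $D(p,2)$ it is the sum of the real part of a holomorphic function and a function with bounded $C^1$ norm. So for a holomorphic vector-valued function $\sigma$, Cauchy's estimates give
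\begin{equation}\label{local}
\big(|\sigma|e^{-\varphi}\big)(p)+\big|\nabla(|\sigma|e^{-\varphi})\big|(p)\le C'\Big(\int_{D(p,1)}|\sigma|^2e^{-2\varphi}\Big)^{1/2},
\end{equation}
where the gradient is understood as a local Lipschitz constant.

\begin{lemma}\label{lem-sampling}
If $\Gamma=t\Z[i]$ with $t$ small, then $f\mapsto f|_\Gamma$ embeds $\B_2$ as a subshift of $K^\Gamma$, and $d$ is a standard metric on it.
\end{lemma}
\begin{proof}
For $f,g\in\B_2$, the function $\rho=|\hat f\wedge\hat g|/(|\hat f||\hat g|)$ is comparable to $\dist(f,g)$. Put $m=\sup_z\rho(z)e^{-|z|}$. Let $p\in\Gamma$ be nearest to $z$. By \eqref{local},
$$\rho(z)\le\rho(p)+Ct\,m\,e^{|z|+2}.$$
For small $t$ this yields $m\le2e\sup_{p\in\Gamma}\rho(p)e^{-|p|}$. So sampling is injective, and the second inequality in \eqref{standard} holds with weights $Ce^{-|p|}$. The first inequality is clear.
\end{proof}

Fix such a lattice $\Gamma$. To obtain polynomial models, we represent all curves in one space of entire functions.

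\begin{lemma}\label{lem-lift}
There are constants $\tau,J,C_1$ such that each $f\in\B_2$ has an entire $(N+1)\times J$ matrix function $\Phi$ of rank one satisfying
$$f=\Phi\Phi^*/|\Phi|^2,\qquad1\le|\Phi(z)|e^{-\tau|z|^2}\le C_1.$$
\end{lemma}
\begin{proof}
Put $\varphi=\tau|z|^2-\log|\hat f|$ and $\psi_p=\varphi-2\sqrt{1+|z-p|^2}$ for $p\in\C$. Fix $\tau$ so large that $\Delta\psi_p\ge1$. All constants below are independent of $f$ and $p$.

Choose a holomorphic $h$ with $|e^h|e^{-\varphi}$ bounded above and below on $D(p,1)$. Let $\chi$ be a cutoff function supported in this disc and equal to $1$ on $D(p,1/2)$. By H\"ormander's theorem \cite{Ho}, the equation $\bar\partial v=e^h\bar\partial\chi/(z-p)$ has a solution with $\int|v|^2e^{-2\psi_p}\le C$. The function $\sigma_p=\chi e^h-(z-p)v$ is entire, and $\sigma_p(p)=e^{h(p)}$. By \eqref{local},
$$|\sigma_p|e^{-\varphi}\le Ce^{-|z-p|}\ \text{ on }\C,\qquad|\sigma_p|e^{-\varphi}\ge c_0\ \text{ on }D(p,r_0)$$
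for some $c_0,r_0>0$.

For large $\ell$, sum the $\sigma_p$ over a translate of $\ell\Z[i]$. The sum, multiplied by $e^{-\varphi}$, is bounded, and it has modulus at least $c_0/2$ on the discs $D(p,r_0)$ around the points of this translate. A fixed number $J$ of translates suffice for these discs to cover $\C$. Let $\sigma$ be the row vector of the $J$ sums, and take $\Phi=(2/c_0)\hat f\sigma$.
\end{proof}

\begin{proposition}\label{prop-brody}
If $0<\lambda<\lambda'\le2$, then the pair $(\B_\lambda,\B_{\lambda'})$ has polynomial models.
\end{proposition}
\begin{proof}
Let $F_n=\Gamma\cap D(0,n)$. Let $\Gamma'=q^{-1}\Gamma$, where the integer $q$ will be chosen large in terms of $\lambda'-\lambda$. Fix finitely many homogeneous polynomials $P$ that define the cone of $(N+1)\times J$ matrices of rank at most one whose columns lie in the cone over $M$.

We consider matrices $\Phi$ of polynomials in $z$ of degree at most $C_2n^2$, with $C_2$ fixed below, and write $\Pi=\Phi\Phi^*/|\Phi|^2$. Let $A_n$ be the set of $u\in K^{F_n}$ for which some such $\Phi$ satisfies the following conditions:
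\begin{enumerate}
\item[(i)] $\int_{D(p,1)}|\Phi|^2e^{-2\tau|z|^2}\le4C_1^2$ and $|\Phi(p)|e^{-\tau|p|^2}\ge1/2$ for all $p\in\Gamma'\cap D(0,2n)$;
\item[(ii)] $|\partial_x\Pi(p)|\le\lambda+1/n$ for the same points $p$;
\item[(iii)] $\int_{D(0,2n)}|P(\Phi)|^2e^{-2\tau(\deg P)|z|^2}\le1/n$ for each $P$;
\item[(iv)] $|u_p-\Pi(p)|\le1/n$ for all $p\in F_n$.
\end{enumerate}
After squaring and clearing denominators, these are $O(n^2)$ inequalities of bounded degree in $O(n^2)$ real variables, namely $u$ and the real and imaginary parts of the coefficients of $\Phi$. By (i) they define a compact set. This proves (M1).

Let $f\in\B_\lambda$, and take the matrix given by Lemma \ref{lem-lift}. Apply Cauchy's estimates on the circle $|z|=8n$. The tail of the Taylor series beyond degree $C_2n^2$ is at most $C_1e^{64\tau n^2}2^{-\lfloor C_2n^2\rfloor}$ on $D(0,4n)$. Fix $C_2$ so that this is less than $e^{-n^2}$. For large $n$, the truncated matrix then satisfies (i)--(iv) with $u=f|_{F_n}$. This proves (M2).

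For (M3), let $\Phi_n$ and $u^{(n)}$ satisfy (i)--(iv) along a sequence $n\to\infty$, and let $p_n\in F_n$. Put
$$\Psi_n(z)=\Phi_n(p_n+z)\exp\big(-\tau(2\bar p_nz+|p_n|^2)\big).$$
Then $|\Psi_n(z)|e^{-\tau|z|^2}=|\Phi_n(p_n+z)|e^{-\tau|p_n+z|^2}$, and the projector of $\Psi_n$ is that of $\Phi_n$ translated by $p_n$. By (i), a subsequence converges locally uniformly to an entire $\Psi$. This limit satisfies (i) at every point of $\Gamma'$, and $P(\Psi)=0$ for each $P$.

By \eqref{local}, the function $|\Psi|e^{-\tau|z|^2}$ is bounded and Lipschitz, with constants independent of $q$. So for large $q$ it is at least $1/4$ everywhere. Hence $f=\Psi\Psi^*/|\Psi|^2$ is a holomorphic curve in $M$. Recentering as above and using Cauchy's estimates, we see that its second derivatives are bounded independently of $q$. Condition (ii) gives $|df|\le\lambda$ on $\Gamma'$, and so $|df|\le\lambda+C/q\le\lambda'$ everywhere when $q$ is large.

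Finally, if $F+p_n\subset F_n$ for all $n$, then (iv) shows that $u^{(n)}_{p+p_n}\to f(p)$ for $p\in F$. Thus (M3) holds with $L=F\cup\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-brody}]
Let $m=\mdim(\B_1)$. Mean dimension for the action of a lattice is proportional to the covolume of the lattice \cite[Proposition 2.2]{T1}. Rescaling $\C$ therefore gives $\mdim(\B_\lambda)=\lambda^2m$.

Applying \eqref{pair} to $(\B_1,\B_\lambda)$ with $1<\lambda\le2$, we obtain
$$\overline{\mdim}_{\rm M}(\B_1,d)\le\lambda^2m.$$
Applying \eqref{LW} and \eqref{pair} to $(\B_\lambda,\B_1)$ with $\lambda<1$, we obtain
$$\lambda^2m\le\overline{\mdim}_{\rm M}(\B_\lambda,d)\le\sup_{\mu\in M(\B_1,\Gamma)}\underline{\rdim}(\mu,d).$$
Let $\lambda\to1$ in both. Together with \eqref{LW} and \eqref{easy}, this proves \eqref{vp}.

If $m=0$, then $b=0$ for the pair $(\B_1,\B_2)$, and Proposition \ref{prop-upper} shows that $\B_1$ has finite entropy. The converse follows from \eqref{LW}.
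\end{proof}

\section{Sofic variational principles}

\subsection{Definitions}
A sofic approximation $\Sigma$ of $G$ is a sequence of maps $\sigma_i:G\to{\rm Sym}(V_i)$, with $V_i$ finite and $|V_i|\to\infty$, with the following property. For each $g,h\in G$ and $g'\ne e$, the proportion of $v\in V_i$ with $\sigma_i(gh)v=\sigma_i(g)\sigma_i(h)v$ and $\sigma_i(g')v\ne v$ tends to $1$.

On $\X^{V_i}$, let $d_\infty$ and $\bar d$ be the maximum and the average of the coordinate distances. For finite $F\subset G$ and $\delta>0$, put
$$\Map_i(F,\delta)=\{\phi\in\X^{V_i}:\bar d(g\phi,\phi\circ\sigma_i(g))\le\delta\text{ for all }g\in F\},$$
$$S_\Sigma(\X,d,\e)=\inf_{F,\delta}\limsup_{i\to\infty}\frac1{|V_i|}\log\#(\Map_i(F,\delta),d_\infty,\e).$$
The sofic entropy is $\sup_\e S_\Sigma(\X,d,\e)$. The sofic metric mean dimensions are the upper and lower limits of $S_\Sigma(\X,d,\e)/|\log\e|$; see \cite{KL,Li}. Define $\overline S_\Sigma$ in the same way as $S_\Sigma$, with $\bar d$ in place of $d_\infty$.

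Let $P_\phi=|V_i|^{-1}\sum_v\delta_{\phi(v)}$ be the empirical measure of $\phi$. For $\mu\in M(\X,G)$, define
$$R_{\Sigma,\mu}(\e)=\inf_{F,\delta,O}\limsup_{i\to\infty}\frac1{|V_i|}\sup_\xi\inf_\eta I(\xi;\eta).$$
Here $O$ runs over the open neighborhoods of $\mu$ among probability measures on $\X$. The variable $\xi$ runs over random elements of $\Map_i(F,\delta)$ with $P_\xi\in O$, and $\eta$ over random elements of $\X^{V_i}$ with $\E\,\bar d(\xi,\eta)<\e$. An empty supremum is $-\infty$. Thus $R_{\Sigma,\mu}(\e)$ is the rate needed to code the worst source that locally resembles $\mu$.

Define $\overline{\rdim}_\Sigma$ and $\underline{\rdim}_\Sigma$ as the upper and lower limits of $R_{\Sigma,\mu}(\e)/|\log\e|$. As in \eqref{easy}, we have
\begin{equation}\label{easy2}
R_{\Sigma,\mu}(\e)\le S_\Sigma(\X,d,\e).
\end{equation}

\begin{lemma}\label{lem-localize}
Let $F_n\uparrow G$, $\delta_n\to0$ and $i_n\to\infty$, and let $\xi_n$ be a random element of $\Map_{i_n}(F_n,\delta_n)$. Then there is $\mu\in M(\X,G)$ such that $\limsup_n\p(P_{\xi_n}\in O)>0$ for every open neighborhood $O$ of $\mu$.
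\end{lemma}
\begin{proof}
The measures $P_{\xi_n}$ are asymptotically invariant, uniformly in the outcome. So a limit point of their laws is supported on $M(\X,G)$. Take $\mu$ in its support.
\end{proof}

\subsection{Arbitrary systems}

\begin{proof}[Proof of Theorem \ref{th-sofic}(1)]
Fix $D>2$ and $\e>0$. A diagonal argument gives $F_n,\delta_n,i_n$ as in Lemma \ref{lem-localize}, and sets $E_n\subset\Map_{i_n}(F_n,\delta_n)$ that are $2D\e$-separated for $\bar d$, with
$$\liminf_n|V_{i_n}|^{-1}\log|E_n|\ge\overline S_\Sigma(\X,d,5D\e).$$
Apply the lemma to the uniform measures on $E_n$ to get $\mu$.

Given $O\ni\mu$, the set $E_n'=\{\phi\in E_n:P_\phi\in O\}$ contains a fixed positive proportion of $E_n$ for infinitely many $n$. Let $\xi$ be uniform on $E_n'$, and suppose $\E\,\bar d(\xi,\eta)<\e$. With probability at least $1-1/D$, $\xi$ is the unique point of $E'_n$ nearest to $\eta$. Fano's inequality gives $I(\xi;\eta)\ge(1-1/D)\log|E_n'|-\log2$. Hence
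\begin{equation}\label{fano}
R_{\Sigma,\mu}(\e)\ge(1-1/D)\,\overline S_\Sigma(\X,d,5D\e).
\end{equation}

We compare the two metrics as in \cite{LT1,CDZ}. Let $0<\kappa<1$ and $\e<1$. In a set of $\bar d$-diameter less than $\e$, each point is within $\e^{1-\kappa}$ of a fixed member at all but $\e^\kappa|V_i|$ coordinates. Choosing these coordinates and covering each of them separately gives
$$S_\Sigma(\X,d,3\e^{1-\kappa})\le\overline S_\Sigma(\X,d,\e)+\log2+\e^\kappa\log\#(\X,d,\e).$$
Divide by $|\log\e|$, use tame growth, and let $\kappa\to0$. It follows that $S_\Sigma$ and $\overline S_\Sigma$ have the same upper and lower growth rates. Now use \eqref{easy2} and \eqref{fano}, and let $D\to\infty$.
\end{proof}

\subsection{Semi-algebraic systems}
Let $\X$ be given by \eqref{sft}, with a standard metric. For $\gamma>0$, let $A_i(\gamma)$ be the set of $u\in K^{V_i}$ for which there are $\ell_v\in\mathcal L$, $v\in V_i$, with
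$$\sum_{v\in V_i}\sum_{g\in W}|u_{\sigma_i(g)v}-(\ell_v)_g|^2\le\gamma|V_i|.$$
This set has complexity $(C|V_i|,C)$, where $C$ does not depend on $\gamma$ or $i$.

\begin{lemma}\label{lem-transfer}\
\begin{enumerate}
\item For each $\gamma$ there are $F,\delta$ such that $(\phi(v)_e)_v\in A_i(\gamma)$ for all $\phi\in\Map_i(F,\delta)$.
\item For each $F,\delta$ there is $\gamma$ such that, for all large $i$, there is a Borel map $u\mapsto\phi_u\in\Map_i(F,\delta)$ on the $\gamma$-neighborhood of $A_i(\gamma)$ in the supremum norm, with
$$\frac1{|V_i|}\sum_v|\phi_u(v)_e-u_v|_\infty\le\delta.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $\ell_v=\phi(v)|_W$. By \eqref{standard},
\begin{equation}\label{coordinates}
c\,|\phi(v)_g-\phi(\sigma_i(g)v)_e|_\infty\le d\big(g\phi(v),\phi(\sigma_i(g)v)\big).
\end{equation}
So $F=W$ and a small $\delta$ suffice.

For (2), put $u^v=(u_{\sigma_i(g)v})_{g\in G}\in\widetilde K^G$. Fix a large finite window in $G$. If $\gamma$ is small and $i$ is large, then for most $v$ the configuration $u^v$ nearly satisfies all conditions of \eqref{sft} in this window. By compactness, $u^v$ is then close to $\X$. Moreover, for most $v$ and all $g\in F$, the configurations $gu^v$ and $u^{\sigma_i(g)v}$ agree on the window. Let $\phi_u(v)$ be a Borel choice of a point of $\X$ nearest to $u^v$.
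\end{proof}

\begin{proof}[Proof of Theorem \ref{th-sofic}(2)]
Call $s>0$ admissible if there is $\theta>0$ such that, for every $\gamma$, the set $A_i(\gamma)$ has $(\lceil s|V_i|\rceil,\theta)$-balls for infinitely many $i$. Let $b$ be the supremum of the admissible numbers, or $0$ if there are none.

Fix $s>b$ and $0<\e\le1$. For some $\gamma$, alternative (b) of Theorem \ref{th-ball} fails for $A_i(\gamma)$ with $k=\lceil s|V_i|\rceil$, for all large $i$. So $A_i(\gamma)$ meets at most $e^{C|V_i|}\e^{-k}$ cells of an $\e$-grid.

Choose a finite $L$ with $\sum_{g\notin L}\alpha_g<\e/2$. Take $F\supset L$ and $\delta$ as in Lemma \ref{lem-transfer}(1). By \eqref{coordinates}, the cell of $(\phi(v)_e)_v$ determines $\phi(v)$ to within $C\e$, except on a set of vertices whose proportion tends to zero with $\delta$. If $\delta$ is small enough in terms of $\e$, then specifying this set, and the values on it to within $\e$, costs a factor at most $e^{|V_i|}$. All constants $C$ here are independent of $s$ and $\e$. Letting $s\downarrow b$ and rescaling $\e$, we obtain
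\begin{equation}\label{sofic-upper}
S_\Sigma(\X,d,\e)\le b|\log\e|+C\qquad(0<\e\le1).
\end{equation}

Now let $s$ be admissible, with radius $\theta$. Choose $F_n\uparrow G$ and $\delta_n\to0$. Then choose $\gamma_n$ and large $i_n$ such that Lemma \ref{lem-transfer}(2) applies and the $\gamma_n$-neighborhood of $A_{i_n}(\gamma_n)$ contains a $(k_n,\theta)$-ball with $k_n\ge s|V_{i_n}|$. Let $u_n$ be distributed on this ball as in Lemma \ref{lem-ball}(2). Apply Lemma \ref{lem-localize} to $\xi_n=\phi_{u_n}$ to get $\mu$.

Fix $O\ni\mu$ and $0<\e<\theta$. For some $p>0$ and infinitely many $n$, the event $P_{\xi_n}\in O$ has probability at least $p$. Condition on this event. Each cell of an $\e$-grid then has probability at most $p^{-1}(\e/\theta)^{k_n}$, so
$$H([u_n])\ge s|V_{i_n}|\log(\theta/\e)+\log p.$$
Given $\eta$ with $\E\,\bar d(\xi_n,\eta)<\e$, couple it so that $\eta$ and $u_n$ are conditionally independent given $\xi_n$. Then $I(\xi_n;\eta)=I(u_n;\eta)$. The expected average distance between the coordinates of $u_n$ and the points $\eta(v)_e$ is at most $\e/c+\delta_n$. For large $n$, Lemma \ref{lem-grid}(2) applies with $B=1+1/c$, and we get
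$$R_{\Sigma,\mu}(\e)\ge s\log(\theta/\e)-(3+1/c)a.$$
Thus $\underline{\rdim}_\Sigma(\mu,d)\ge s$.

If there is no admissible number, we apply Lemma \ref{lem-localize} to any sequence of microstates. These exist because the sofic entropy is not $-\infty$, and we get a measure with $R_{\Sigma,\mu}\ge0$. In both cases $\sup_\mu\underline{\rdim}_\Sigma(\mu,d)\ge b$. Together with \eqref{easy2} and \eqref{sofic-upper}, this proves the theorem.
\end{proof}

\begin{remark}\label{rem-sofic}
The proof identifies $b$ with the normalized dimension of the largest balls in the spaces of approximate solutions. Li's topological sofic mean dimension is defined through $\Map_i(F,\delta)\subset\X^{V_i}$, and is at most $b$ \cite{Li}. The map $u\mapsto\phi_u$ need not be continuous, so our argument does not give the reverse inequality in general. For amenable groups, the tiling in Proposition \ref{prop-lower}(1) avoids this difficulty.
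\end{remark}

\end{document}
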